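\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Conformally K\"ahler Ricci-flat manifolds]{A curvature criterion for complete Ricci-flat four-manifolds to be conformally K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete oriented Ricci-flat four-manifold on which the determinant of the self-dual Weyl tensor $W^+$ does not change sign is either anti-self-dual or, up to a double covering, conformal to a K\"ahler surface with positive nonconstant scalar curvature. Nothing is assumed about curvature decay, energy, volume growth or topology. The same conclusion holds if the largest eigenvalue of $W^+$ is everywhere at least twice the middle one. When the volume growth exponent is at most $10/3$, the factor $2$ may be replaced by any constant greater than $1$. The Atiyah--Hitchin metric shows that, in contrast with the compact case, a mere strict inequality between the two eigenvalues is not enough. The main tool is a new divergence inequality, leading to a scale-invariant $L^2$ estimate. We also obtain a pointwise local form of the criterion, valid for all Einstein constants.
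\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}\label{intr}

This paper deals with the problem of recognizing, from the curvature alone, those Einstein metrics which are conformal to K\"ahler metrics. We solve it for all pairs $(M,h)$ in which
\begin{equation}\label{rfl}
\parbox{.84\textwidth}{$M$ is a connected oriented four-manifold and $h$ is a complete Ricci-flat Riemannian metric on $M$.}
\end{equation}
The property to be recognized reads as follows.
\begin{equation}\label{cka}
\parbox{.84\textwidth}{On $M$, or on a double covering of $M$, one has $h=g/\tau^2$ for a K\"ahler metric $g$ compatible with the orientation and a nonconstant $C^\infty$ function $\tau>0$.}
\end{equation}
Our criterion is Theorem~\ref{main}. If the self-dual Weyl tensor $W^+$ of a pair with (\ref{rfl}) is not identically zero, then (\ref{cka}) holds precisely when $\det W^+$ does not change sign. Thus, a pointwise inequality forces the existence of a complex structure, a K\"ahler metric and a Killing field, whatever the behavior of $h$ at infinity.

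Derdzinski and Maschler \cite{moduli} classified the compact K\"ahler manifolds $(M,g)$ of complex dimension $m>2$ for which $g/\tau^2$ is Einstein wherever $\tau\ne0$, with $\tau$ nonconstant. They relied on the fact \cite{local} that such a metric is locally built from a K\"ahler-Einstein base and a function of one variable. For $m=2$ they needed an extra hypothesis, since conformally K\"ahler Einstein four-manifolds are locally far less rigid. In return, these are detected by their curvature: $W^+$ has a repeated eigenvalue \cite{derdzinski}.

Wu \cite{wu} discovered that, for compact Einstein manifolds, this equality of eigenvalues follows from the open condition $\det W^+>0$. LeBrun \cite{lebrun} gave another proof and weakened the hypothesis. Catino and Dameno \cite{catino-dameno} then showed that it suffices for the largest eigenvalue of $W^+$ to be everywhere simple.

The noncompact case includes the Kerr, Chen--Teo and Taub-bolt metrics and, with the non-hyperk\"ahler orientation, the Taub--NUT and Eguchi--Hanson metrics. They all satisfy (\ref{rfl}) and (\ref{cka}); see \cite{biquard-gauduchon} and \cite{li}. Biquard, Gauduchon and LeBrun \cite{bgl} extended Wu's criterion to Ricci-flat metrics that satisfy fall-off conditions of ALF type. The strongest earlier result is again in \cite{catino-dameno}. It assumes a uniform gap between the two largest eigenvalues, along with either square-integrable curvature, or volume growth $O(R^{d})$ and curvature decay $O(R^{-k})$ with $d<2+2k/3$. Such assumptions are restrictive: pairs with (\ref{rfl}) may have infinite topological type \cite{akl}, and then any volume growth exponent between $3$ and $4$ can occur \cite{hattori}.

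The earlier proofs integrate a divergence identity, and the asymptotic hypotheses serve to dispose of a boundary term. Without those hypotheses, the identity yields only an $L^{5/3}$ estimate, which is too weak once the volume grows faster than $R^{10/3}$. In \S\ref{quad} we exhibit a different vector field, whose divergence gives an estimate in $L^2$. This is the scale-invariant exponent, and Bishop's volume bound then does the rest. The idea of raising the exponent of an integral curvature estimate until it defeats the volume growth comes from Schoen, Simon and Yau \cite{ssy}. A second, independent proof of the determinant criterion uses a new subsolution (\S\ref{subs}) and the maximum principle. It has a purely local form, Theorem~\ref{point}.

\section{Statement of the main results}\label{stat}

All manifolds are assumed connected. For an oriented Riemannian four-manifold $(M,h)$ we denote by $s$ the scalar curvature, and by $V(R)$ the volume of the ball $B_R$ of radius $R$ about a fixed point. We treat $W^+$ as a traceless self-adjoint endomorphism of the bundle $\Lambda^+$ of self-dual $2$-forms, with the eigenvalues
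\[
\lambda_1\,\ge\,\lambda_2\,\ge\,\lambda_3 .
\]
Wherever $W^+\ne0$, we thus have $\lambda_1>0>\lambda_3$ and $-1/2\le\lambda_2/\lambda_1\le1$, while the sign of $\det W^+$ is opposite to that of $\lambda_2$. If (\ref{rfl}) holds and $W^+=0$ identically, then $h$ is locally hyperk\"ahler.

\begin{thm}\label{main}
For any pair $(M,h)$ with {\rm(\ref{rfl})} such that $W^+$ is not identically zero, the following four conditions are equivalent.
\begin{enumerate}
\item[a)] $(M,h)$ has the property {\rm(\ref{cka})}.
\item[b)] $\det W^+>0$ everywhere.
\item[c)] $\det W^+\ge0$ everywhere, or $\det W^+\le0$ everywhere.
\item[d)] $2\lambda_2\le\lambda_1$ everywhere.
\end{enumerate}
If they hold, then $\lambda_2=\lambda_3$, one may choose $\tau=\lambda_1^{1/3}$ in {\rm(\ref{cka})}, and $g$ has the scalar curvature $6\tau$.
\end{thm}

The Einstein condition enters our integral estimates only through its consequence $\dv W^+=0$. Theorem~\ref{main} is derived in \S\ref{prfs} from the next result, the volume hypothesis of which holds whenever the Ricci curvature is nonnegative.

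\begin{thm}\label{quart}
Let a complete oriented Riemannian four-manifold satisfy $\dv W^+=0$, $s\ge0$ and $\liminf_{R\to\infty}R^{-4}V(R)<\infty$.
\begin{enumerate}
\item[a)] If $2\lambda_2\le\lambda_1$ everywhere, then $\lambda_2=\lambda_3$ everywhere.
\item[b)] If $10\lambda_2\ge9\lambda_3$ everywhere, then $W^+=0$.
\end{enumerate}
\end{thm}

Consequently, for every pair with (\ref{rfl}) that is neither anti-self-dual nor as in (\ref{cka}), the ratio $\lambda_2/\lambda_1$ assumes values above $1/2$ as well as values below $-9/19$. Under a stronger volume bound, any uniform gap suffices, still with no assumption on the size of the curvature.

\begin{thm}\label{slow}
Let a complete oriented Riemannian four-manifold satisfy $\dv W^+=0$ and $\liminf_{R\to\infty}R^{-10/3}V(R)<\infty$, and let $\rho\in[0,1)$ be a constant.
\begin{enumerate}
\item[a)] If $\lambda_2\le\rho\lambda_1$ everywhere, then $\lambda_2=\lambda_3$ everywhere.
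\item[b)] If $s\ge0$ and $\lambda_2\ge\rho\lambda_3$ everywhere, then $W^+=0$.
\end{enumerate}
\end{thm}

The uniformity of the gap in (a) cannot be dropped, as we verify in \S\ref{athi}:

\begin{prop}\label{sharp}
The Atiyah--Hitchin metric, with its non-hyperk\"ahler orientation, satisfies {\rm(\ref{rfl})}, has cubic volume growth, and has $\lambda_1>\lambda_2$ at every point. However, $\lambda_2\ne\lambda_3$ somewhere.
\end{prop}

Thus, the compact theorem of \cite{catino-dameno} fails for complete Ricci-flat manifolds. We do not know whether the factor $2$ in Theorem~\ref{main}(d) can be replaced by an arbitrary constant greater than $1$.

\begin{cor}\label{finvo}
A complete oriented Einstein four-manifold of finite volume, with $s<0$ and $\lambda_2\le\rho\lambda_1$ for a constant $\rho\in[0,1)$, must have $W^+=0$.
\end{cor}

Applied to a K\"ahler-Einstein surface with the reversed orientation, this conclusion means constant holomorphic sectional curvature. The pinching theorem of Siu and Yang \cite{siu-yang}, in the sharp form given to it in \cite{catino-dameno}, therefore extends from compact surfaces to complete surfaces of finite volume with $s<0$.

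Our last result, proved in \S\ref{pwes}, needs no completeness and allows any Einstein constant.

\begin{thm}\label{point}
There is a universal constant $C$ with the following property. Let $B$ be a ball of radius $R$, with compact closure, in an oriented Einstein four-manifold, and let $K=R^{-2}+\max(-s,0)$. Then, at the center of $B$,
\begin{enumerate}
\item[a)] $(\lambda_2-\lambda_3)^5\le CK\lambda_1^4$, provided that $\det W^+\ge0$ on $B$;
\item[b)] $|W^+|\le CK$, provided that $\det W^+\le0$ on $B$.
\end{enumerate}
\end{thm}

\section{The eigenframe equations}\label{eige}

From now on $(M,h)$ is an oriented Riemannian four-manifold with $\dv W^+=0$. We identify $1$-forms with vector fields, and a skew-adjoint endomorphism $J$ of $TM$ with the $2$-form $h(J\,\cdot\,,\cdot\,)$. A dot denotes the inner product, and $\Delta=\dv\nabla$. The curvature operator $\mathcal R$, acting on $2$-forms, is normalized so as to be the identity on the unit sphere. Its $\Lambda^+\to\Lambda^+$ block equals $W^++s/12$.

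Suppose that smooth local sections $J_1,J_2,J_3$ of $\Lambda^+$, with $J_i^2=-1$ and $J_1J_2=J_3$, are eigenvectors of $W^+$ for eigenvalue functions $\mu_1,\mu_2,\mu_3$, listed in any order. Letting $(i,j,k)$ range over the cyclic permutations of $(1,2,3)$, we define $1$-forms $a_i$ and vector fields $u_i$ by
\begin{equation}\label{nbj}
\nabla J_i=a_k\otimes J_j-a_j\otimes J_k,\qquad u_i=-J_ia_i .
\end{equation}
Changing the signs of two of the $J_i$ does not affect the $u_i$. Hence the $u_i$ are globally defined on the set where the eigenvalues are distinct, once an ordering has been fixed. The following equations go back to Derdzi\'nski \cite{derdzinski}; see also \cite{wu}.

\begin{lem}\label{frame}
With the above assumptions,
\begin{align}
\nabla\mu_i&=(\mu_j-\mu_i)u_k+(\mu_k-\mu_i)u_j,\label{bia}\\
\dv u_i&=-2\mu_i-s/6+u_i\cdot u_j+u_i\cdot u_k-u_j\cdot u_k .\label{cur}
\end{align}
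\end{lem}

\begin{proof}
We may assume that $i=1$. As $2W^+=\sum_l\mu_lJ_l\otimes J_l$, the $J_1$ component of the equation $\dv W^+=0$ reads, by (\ref{nbj}),
\[
J_1\nabla\mu_1+(\mu_1-\mu_2)J_2a_3-(\mu_1-\mu_3)J_3a_2=0 .
\]
Applying $J_1$, we get (\ref{bia}).

Next, the Ricci identity and (\ref{nbj}) give $da_1+a_2\wedge a_3=-\mathcal RJ_1$. We take the inner product with the $2$-form $J_1$, of squared norm $2$. With $e$ ranging over an orthonormal basis, the result is
\[
\textstyle\sum_e(\nabla_ea_1)(J_1e)+J_1a_2\cdot a_3=-2\mu_1-s/6 .
\]
On the other hand, by (\ref{nbj}),
\[
\textstyle\dv u_1=\sum_e(\nabla_ea_1)(J_1e)-J_2a_1\cdot a_3+J_3a_1\cdot a_2 .
\]
Now (\ref{cur}) follows, since $J_1a_2\cdot a_3=u_2\cdot u_3$, while $-J_2a_1\cdot a_3=u_1\cdot u_3$ and $J_3a_1\cdot a_2=u_1\cdot u_2$.
\end{proof}

\section{Four divergence formulae}\label{four}

We use one of two orderings. The {\it upper\/} one is $(\mu_1,\mu_2,\mu_3)=(\lambda_1,\lambda_2,\lambda_3)$, and the {\it lower\/} one is $(\mu_1,\mu_2,\mu_3)=(\lambda_3,\lambda_2,\lambda_1)$. In both cases we write $\mu=\mu_1$ and $\tau=|\mu|^{1/3}$, so that $\tau$ is continuous on $M$. On the open set $M'$ where $W^+\ne0$, that is, where $\tau>0$, let
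\begin{equation}\label{qtw}
q=\frac{\mu_2-\mu_3}{\mu}=1+\frac{2\lambda_2}{\mu}\in[0,3],\qquad t=q^2,\qquad w=3-t/3 .
\end{equation}
{\it We assume that $q<3$ on $M'$}, which means that $\mu$ is a simple eigenvalue there. Then $\tau$ is smooth and $q$ is locally Lipschitz on $M'$. On the open set $M''\subset M'$ where $q>0$, the three eigenvalues are distinct, and we have the smooth vector fields
\[
x=\nabla\log\tau,\qquad y=\nabla\log q,\qquad z=\frac{u_3-u_2}{2q},\qquad v=\frac{u_2+u_3}{2}.
\]

\begin{lem}\label{divfo}
On $M''$ one has $v=tz/3-x$, and
\begin{align}
\dv v&=\mu-s/6+|v|^2-t|z|^2,\label{dvv}\\
\dv z&=\mu-2(x+y)\cdot z+w|z|^2,\label{dvz}\\
\dv x&=(t/3-1)\mu+s/6-|x|^2+\tfrac23\,tw|z|^2,\label{dvx}\\
\dv y&=3w\mu-2x\cdot y-2w\,y\cdot z+3w(1-t)|z|^2.\label{dvy}
\end{align}
\end{lem}

\begin{proof}
We have $\mu_1-\mu_2=(3-q)\mu/2$ and $\mu_1-\mu_3=(3+q)\mu/2$, as well as $u_2=v-qz$ and $u_3=v+qz$. Thus, (\ref{bia}) for $i=1$ becomes $3x=tz-3v$, which is our first claim. Subtracting (\ref{bia}) for $i=3$ from (\ref{bia}) for $i=2$, and dividing by $q\mu$, we get $3x+y=-2u_1+3z-v$. Hence
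\begin{equation}\label{uon}
2u_1=wz-2x-y .
\end{equation}

Half the sum of the equations (\ref{cur}) for $i=2,3$ is (\ref{dvv}). Half their difference is $\dv(qz)=q\mu+2q\,u_1\cdot z$. Thus, $\dv z=\mu+(2u_1-y)\cdot z$, and (\ref{uon}) gives (\ref{dvz}). As $\nabla t=2ty$, it follows that
\begin{equation}\label{dtz}
\dv(tz)=t\,(\mu-2x\cdot z+w|z|^2).
\end{equation}
Since $x=tz/3-v$ and $t-t^2/9=tw/3$, relations (\ref{dvv}) and (\ref{dtz}) yield (\ref{dvx}).

Finally, $wz=3z-tz/3$, so that, by (\ref{dvz}) and (\ref{dtz}),
\[
\dv(wz)=w\mu-2w\,x\cdot z-6\,y\cdot z+w^2|z|^2 .
\]
Equation (\ref{cur}) for $i=1$ reads $2\dv u_1=-4\mu-s/3+4u_1\cdot v-2|v|^2+2t|z|^2$. Substituting for $u_1$ and $v$, we obtain
\[
2\dv u_1=-4\mu-s/3+2|x|^2+2x\cdot y-2w\,x\cdot z-\tfrac23\,t\,y\cdot z+\tfrac43\,tw|z|^2 .
\]
By (\ref{uon}), $\dv y=\dv(wz)-2\dv x-2\dv u_1$. The last two displayed formulae and (\ref{dvx}) now give (\ref{dvy}), as $w-8t/3=3(1-t)$.
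\end{proof}

\begin{rem}\label{contn}
By (\ref{nbj}), $2v=-J_1\sum_e(\nabla_eJ_1)e$. This expression involves only the eigenline of $\mu$, and so it extends $v$ to a smooth vector field on $M'$.

On the interior of $M'\smallsetminus M''$, any smooth local frame completing $J_1$ consists of eigenvectors. There (\ref{bia}) gives $u_2=u_3=-x$. Hence the relation $v=tz/3-x$, as well as (\ref{dvv}) and (\ref{dvx}), remain valid on that interior, with $t=0$ and $z=0$. The union of this interior and $M''$ is dense in $M'$. Thus, by (\ref{dvx}) and continuity,
\begin{equation}\label{kat}
\Delta\tau\ge[(t/3-1)\mu+s/6]\,\tau\qquad\text{on }M',
\end{equation}
with equality if $q=0$ identically. This is an eigenvalue version of an inequality of Gursky and LeBrun \cite{gursky-lebrun}.
\end{rem}

\section{A positive-definite quadratic form}\label{quad}

The vector field needed for Theorem~\ref{quart}(a) is
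\begin{equation}\label{fld}
X=f\,(5x+3y+30z),\qquad\text{where}\quad f=\tau^3q^{10/3}.
\end{equation}

\begin{lem}\label{divex}
For $X$ and $f$ as in {\rm(\ref{fld})} we have, on $M''$,
\[
\dv X=f\,[(52-4t/3)\mu+5s/6+Q],
\]
with
\[
Q=10|x|^2+\tfrac{59}{3}\,x\cdot y+10|y|^2+30\,x\cdot z+(40-6w)\,y\cdot z+w(17w-12)|z|^2 .
\]
\end{lem}

In fact, $\nabla\log f=3x+10y/3$, and so
\[
f^{-1}\dv X=(3x+10y/3)\cdot(5x+3y+30z)+5\dv x+3\dv y+30\dv z .
\]
It remains to use (\ref{dvz}) -- (\ref{dvy}). As $t=9-3w$, the coefficient of $\mu$ is $5t/3-5+9w+30=52-4t/3$, and that of $|z|^2$ is $w(10t/3+9-9t+30)=w(17w-12)$.

\begin{lem}\label{posit}
There is a universal constant $\varepsilon>0$ such that $Q\ge\varepsilon(|x|^2+|y|^2+|z|^2)$ whenever $q\le2$.
\end{lem}

\begin{proof}
Condition $q\le2$ means that $5/3\le w\le3$. For $\xi=x+y$ and $\eta=x-y$,
\[
Q=\tfrac{119}{12}|\xi|^2+\tfrac1{12}|\eta|^2+(35-3w)\,\xi\cdot z+(3w-5)\,\eta\cdot z+w(17w-12)|z|^2 .
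\]
Completing the squares, we see that $Q$ is positive definite if and only if
\[
D(w)=w(17w-12)-\tfrac3{119}(35-3w)^2-3(3w-5)^2
\]
is positive. The quadratic polynomial $D$ is concave, while
\[
D(5/3)=\tfrac{245}{9}-\tfrac{2700}{119}>0,\qquad D(3)=69-\tfrac{2028}{119}>0 .
\]
Thus, $D>0$ on $[5/3,3]$, and compactness of this interval gives $\varepsilon$.
\end{proof}

\section{Divergence inequalities}\label{dviq}

Let $q\le q_0$ on $M'$, for a constant $q_0<3$. We consider three cases. Each of them specifies an exponent $\nu$, an open set $U\subset M$, and a function $f>0$ on $U$.
\begin{enumerate}
\item[(i)] The ordering is the upper one, $s\ge0$ and $q_0=2$. We set $\nu=3$, $U=M''$ and $f=\tau^3q^{10/3}$.
\item[(ii)] The ordering is the upper one. We set $\nu=2$, $U=M''$ and $f=\tau^2q^2$.
\item[(iii)] The ordering is the lower one, $s\ge0$, and $\nu\in\{2,3\}$ satisfies $\nu^2q_0^2<36(\nu-1)$. We set $U=M'$ and $f=\tau^\nu$.
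\end{enumerate}
In all three cases we extend $f$ by zero to $M$.

\begin{prop}\label{ineqs}
In each of the cases {\rm(i) -- (iii)} there exist a smooth vector field $X$ on $U$ and a constant $\varepsilon>0$, depending only on $q_0$ and $\nu$, with
\begin{equation}\label{dvi}
\dv X\ge\varepsilon\,(|X|^2/f+\tau^3f)\qquad\text{on }U.
\end{equation}
\end{prop}

\begin{proof}
In case (i), $\mu=\tau^3$, and our claim for the field (\ref{fld}) is clear from Lemmas~\ref{divex} and~\ref{posit}.

In case (ii), let $X=fz$. By (\ref{dtz}), $\dv X=f(\tau^3+w|z|^2)$, while $w\ge3-q_0^2/3>0$. (In one form or another, this is the identity underlying the results of \cite{lebrun}, \cite{bgl} and \cite{catino-dameno}.)

In case (iii), $\mu=-\tau^3$, and we set $X=-fv$. By Remark~\ref{contn}, $X$ is smooth on $M'$. On a dense subset of $M'$, relations (\ref{dvv}) and $x=tz/3-v$ give
\begin{align*}
f^{-1}\dv X&=\tau^3+s/6+(\nu-1)|v|^2-\nu t\,v\cdot z/3+t|z|^2\\
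&\ge\tau^3+(\nu-1-\nu^2q_0^2/36)\,|v|^2 .
\end{align*}
By continuity, (\ref{dvi}) follows everywhere in $M'$.
\end{proof}

\section{The singular sets}\label{sing}

The field $X$ is not defined off $U$. We now show that the complement of $U$ may nevertheless be ignored, without using any information about its structure. In this section and the next, $C$ denotes various positive constants.

\begin{lem}\label{cacci}
The integral $\int_{M'}\varphi^2|\nabla\tau|^2$ is finite for every compactly supported Lipschitz function $\varphi$ on $M$.
\end{lem}

In fact, by (\ref{kat}), $\Delta\tau\ge-C$ on $M'\cap\operatorname{supp}\varphi$. For $\sigma>0$, let us multiply this inequality by $\varphi^2\max(\tau-\sigma,0)$, which has compact support in $M'$. Integrating by parts, we get
\[
\int_{\tau>\sigma}\varphi^2|\nabla\tau|^2\le C\int_M\varphi^2\tau+2\int_{\tau>\sigma}\tau|\varphi|\,|\nabla\varphi|\,|\nabla\tau| .
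\]
By the Schwarz inequality, the left-hand side is bounded independently of $\sigma$.

\begin{lem}\label{hardy}
In each of the cases {\rm(i) -- (iii)} of\/ {\rm\S\ref{dviq}}, with $\varepsilon$ as in {\rm(\ref{dvi})},
\begin{equation}\label{hdy}
\varepsilon^2\int_M\tau^3f\varphi^2\le\int_Mf\,|\nabla\varphi|^2
\end{equation}
for every compactly supported Lipschitz function $\varphi$ on $M$.
\end{lem}

\begin{proof}
If $\varphi$ has compact support in $U$, then (\ref{hdy}) follows from (\ref{dvi}), since
\[
\int\varphi^2\dv X=-2\int\varphi\,X\cdot\nabla\varphi\le\varepsilon\int\varphi^2|X|^2/f+\varepsilon^{-1}\!\int f|\nabla\varphi|^2 .
\]
For $\sigma>0$, let $\theta_\sigma:[0,\infty)\to[0,1]$ be the function equal to $0$ on $[0,\sigma]$, equal to $1$ on $[2\sigma,\infty)$, and affine in between.

Suppose next that $\varphi$ has compact support in $M'$, and that we are in case (i) or (ii). Then (\ref{hdy}) holds for $\varphi\,\theta_\sigma(q)$. On $\operatorname{supp}\varphi$ we have $f\le Cq^2$, and $|\nabla q|\le C$ almost everywhere. Hence
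\[
\int f\varphi^2|\nabla\theta_\sigma(q)|^2\le C\operatorname{Vol}\big(\{\sigma<q<2\sigma\}\cap\operatorname{supp}\varphi\big),
\]
which tends to $0$ as $\sigma\to0$. Thus, in all three cases, (\ref{hdy}) holds whenever $\varphi$ has compact support in $M'$.

For an arbitrary $\varphi$, we now apply (\ref{hdy}) to $\varphi\,\theta_\sigma(\tau)$. As $f\le C\tau^2$ on $\operatorname{supp}\varphi$,
\[
\int f\varphi^2|\nabla\theta_\sigma(\tau)|^2\le C\int_{\sigma<\tau<2\sigma}\varphi^2|\nabla\tau|^2 .
\]
By Lemma~\ref{cacci}, the right-hand side tends to $0$ as $\sigma\to0$. This completes the proof.
\end{proof}

\section{Integral estimates}\label{ines}

We continue to assume one of (i) -- (iii) in \S\ref{dviq}. Let $p=1+\nu/3$, and let $I(\Omega)=\int_\Omega\tau^3f$ for $\Omega\subset M$.

\begin{lem}\label{estim}
If $B_{2R}$ has compact closure, then, with $C$ depending only on $q_0$ and $\nu$,
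\begin{align}
I(B_R)&\le CR^{-2p}\,V(2R),\label{ion}\\
I(B_R)&\le C\,[I(B_{2R}\smallsetminus B_R)]^{1-1/p}\,[R^{-2p}\,V(2R)]^{1/p}.\label{itw}
\end{align}
\end{lem}

\begin{proof}
Let $\chi:M\to[0,1]$ be a Lipschitz function equal to $1$ on $B_R$ and to $0$ off $B_{2R}$, with $|\nabla\chi|\le1/R$. We set $A=B_{2R}\smallsetminus B_R$. As $f\le C\tau^\nu$, we have $f^{p/(p-1)}=f^{1+3/\nu}\le C\tau^3f$. Thus, (\ref{hdy}) for $\varphi=\chi^p$ and H\"older's inequality give
\[
\int_M\tau^3f\chi^{2p}\le CR^{-2}\!\int_Af\chi^{2p-2}\le CR^{-2}\Big(\int_A\tau^3f\chi^{2p}\Big)^{1-1/p}V(2R)^{1/p}.
\]
Both assertions follow.
\end{proof}

\begin{prop}\label{vanis}
If, in addition, $(M,h)$ is complete and $\liminf_{R\to\infty}R^{-2p}V(R)<\infty$, then $U$ is empty.
\end{prop}

In fact, let $R\to\infty$ through a sequence along which $R^{-2p}V(2R)$ is bounded. By (\ref{ion}), $I(M)<\infty$. Hence $I(B_{2R}\smallsetminus B_R)\to0$, and (\ref{itw}) gives $I(M)=0$. However, $\tau^3f>0$ on $U$.

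\begin{rem}\label{energ}
In case (i), $p=2$. If $h$ is Ricci-flat, (\ref{ion}) and Bishop's inequality thus bound $\int_{B_R}\lambda_1^2\,q^{10/3}$ by a universal constant, as soon as $B_{2R}$ has compact closure and $2\lambda_2\le\lambda_1$ on $B_{2R}$.
\end{rem}

\section{Proofs of the global results}\label{prfs}

\begin{proof}[Proof of Theorem~\ref{quart}]
In (a) we use the upper ordering. By (\ref{qtw}), $q\le2$, and we are in case (i) of \S\ref{dviq}, with $p=2$. According to Proposition~\ref{vanis}, $M''$ is empty. In other words, $\lambda_2=\lambda_3$.

In (b) we use the lower ordering. Now $\lambda_2/\mu\le9/10$, so that $q\le14/5$. Since $(14/5)^2<8$, we are in case (iii) with $\nu=3$ and $p=2$. Hence $M'$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slow}]
With the upper ordering in (a), and the lower one in (b), we have $q\le q_0=1+2\rho<3$. Thus, Proposition~\ref{vanis} applies to case (ii) or, respectively, to case (iii) with $\nu=2$. In both cases $2p=10/3$.
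\end{proof}

We will use the following result of Derdzi\'nski \cite[Propositions 4 and 5]{derdzinski}.
\begin{equation}\label{der}
\parbox{.84\textwidth}{Let $W^+$ of an oriented Einstein four-manifold $(M,h)$ have a repeated eigenvalue at every point, without being identically zero. Then $W^+\ne0$ everywhere. If $\mu$ is its simple eigenvalue and $\tau=|\mu|^{1/3}$, then $g=\tau^2h$ is a K\"ahler metric for the two local almost complex structures $\pm J$ that span the eigenline of $\mu$, and $J\nabla(1/\tau)$ is a Killing field.}
\end{equation}
Recall also that $W^+$ of a K\"ahler surface with the scalar curvature $s_g$ has the eigenvalues $s_g/6$, $-s_g/12$ and $-s_g/12$.

\begin{proof}[Proof of Theorem~\ref{main}]
The Bianchi identity gives $\dv W^+=0$, and Bishop's inequality gives $V(R)\le\pi^2R^4/2$. Thus, Theorem~\ref{quart} applies.

Obviously, (b) implies (c). Let us assume (c). If $\det W^+\le0$ everywhere, then $\lambda_2\ge0$, and Theorem~\ref{quart}(b) yields $W^+=0$, contrary to our hypothesis. Therefore $\det W^+\ge0$, that is, $\lambda_2\le0$, and (d) follows.

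Next, let us assume (d). By Theorem~\ref{quart}(a), $\lambda_2=\lambda_3$. Hence, by (\ref{der}), $\lambda_1>0$ everywhere and $\det W^+=\lambda_1^3/4$, which proves (b). Also by (\ref{der}), $g=\tau^2h$ with $\tau=\lambda_1^{1/3}$ is K\"ahler on the double covering formed by $\pm J$, or on $M$ itself if that covering is trivial. The simple eigenvalue of $W^+$ for $g$ is $\lambda_1/\tau^2=\tau$, so that $s_g=6\tau$. The equality case of (\ref{kat}) reads $\Delta\tau=-\tau^4$, and so $\tau$ is nonconstant. This proves (a) and the final clause.

Finally, (a) and conformal invariance show that $W^+$ has a repeated eigenvalue at every point. By (\ref{der}), $\det W^+$ then has no zeros, and (c) follows since $M$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finvo}]
By Theorem~\ref{slow}(a), $\lambda_2=\lambda_3$. If $W^+$ were not identically zero, (\ref{der}) would give $M'=M$. Then, by Remark~\ref{contn},
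\[
\dv(-x)=\lambda_1-s/6+|x|^2\ge|s|/6+|x|^2 .
\]
Integration by parts would now yield $|s|\int\varphi^2\le6\int|\nabla\varphi|^2$ for all compactly supported Lipschitz functions $\varphi$. Taking for $\varphi$ the cutoff $\chi$ of \S\ref{ines}, we would obtain $|s|\,V(R)\le6R^{-2}\operatorname{Vol}M$, which is absurd for large $R$.
\end{proof}

\section{A subsolution}\label{subs}

For $t\in[0,1]$, let
\[
\beta=\beta(t)=\Big(\frac1{81}+\frac{1-t}{2}\Big)^{1/2},\qquad\text{so that}\quad\frac19\le\beta<\frac34\quad\text{and}\quad\beta(0)>\frac35 .
\]
We define an increasing function $\Psi$ on $(0,1]$ by $q\Psi'(q)=\Psi(q)/\beta(q^2)$ and $\Psi(1)=1$. The ratio $\Psi(q)/q^{1/\beta(0)}$ has a finite positive limit as $q\to0$. Hence $\Psi$ extends continuously to $[0,1]$, with $\Psi(0)=0$, and
\begin{equation}\label{psi}
C^{-1}q^{5/3}\le\Psi(q)\le1
\end{equation}
for a universal constant $C$.

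\begin{lem}\label{subso}
With the upper ordering, let $q\le1$ on $M'$. Then $F=\tau\Psi(q)$ satisfies, on $M''$, the inequality
\[
\Delta F\ge7F^4+sF/6 .
\]
\end{lem}

\begin{proof}
Let $b=1/\beta$. Then $\nabla\log F=x+by$, while $\nabla b=b^2t\,y/(2\beta)$. By (\ref{dvx}) and (\ref{dvy}), all terms containing $x$ cancel from $\Delta F/F=\dv(x+by)+|x+by|^2$, and we are left with
\[
\Delta F/F=(3wb-1+t/3)\mu+s/6+P,
\]
where
\[
P=b^2\Big(1+\frac t{2\beta}\Big)|y|^2-2wb\,y\cdot z+w\Big[3b(1-t)+\frac{2t}3\Big]|z|^2 .
\]
As $3w\ge8$ and $b\ge1$, the coefficient of $\mu$ is at least $7$. Also, $\mu=\tau^3\ge F^3$. It remains to show that $P\ge0$. Since $3w=9-t$, this will follow from the inequality
\begin{equation}\label{bet}
\Big(1+\frac t{2\beta}\Big)\,[\,9(1-t)+2t\beta\,]\ge(9-t)\beta .
\end{equation}
Now $(1-t)/(2\beta)=\beta-1/(81\beta)\ge\beta-1/9$. The left-hand side of (\ref{bet}) is therefore at least $(9-t)(1-t)+11t\beta$. This exceeds the right-hand side by $(1-t)(9-t-9\beta)+3t\beta$, which is positive as $9\beta<7$.
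\end{proof}

\section{Pointwise estimates}\label{pwes}

\begin{proof}[Proof of Theorem~\ref{point}]
In (a) we use the upper ordering and set $F=\tau\Psi(q)$, with $F=0$ off $M'$. In (b) we use the lower ordering and set $F=\tau$. In both cases $q\le1$ by (\ref{qtw}), and $F$ is continuous on the closure of $B$. Wherever $F>0$ in $B$, the function $F$ is smooth and, by Lemma~\ref{subso} or (\ref{kat}),
\begin{equation}\label{kel}
\Delta F/F\ge2F^3/3-K/6 .
\end{equation}

The rest is the standard maximum-principle argument, cf.\ \cite{cheng-yau}. Let $r$ be the distance from the center of $B$, and let $\chi=R^2-r^2$. We may assume that $\chi^{2/3}F$ has a positive maximum, attained at a point of $B$. By Calabi's barrier device \cite{calabi}, we may treat $r^2$ as smooth at that point. The Laplacian comparison theorem gives $\Delta r^2\le8+2R\sqrt K\le10R^2K$, since $R^2K\ge1$.

At the maximum point, $\nabla\log F=-\frac23\nabla\log\chi$ and $\Delta\log F\le-\frac23\Delta\log\chi$. Hence
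\[
\frac{\Delta F}{F}\le\frac23\,\frac{\Delta r^2}{\chi}+\frac{10}9\,\frac{|\nabla\chi|^2}{\chi^2}\le\frac{20R^2K}{3\chi}+\frac{40R^2}{9\chi^2}.
\]
Combined with (\ref{kel}) and the inequality $\chi\le R^2$, this gives $\chi^2F^3\le18R^4K$ at the maximum point, and so everywhere in $B$. Thus, $F^3\le18K$ at the center.

In (b), our claim follows since $|W^+|\le C\tau^3$. In (a), (\ref{psi}) gives $\lambda_1q^5\le CK$, while $\lambda_2-\lambda_3=q\lambda_1$.
\end{proof}

Letting $R\to\infty$ in Theorem~\ref{point}, and using (\ref{der}), one gets a second proof that (c) implies (a) in Theorem~\ref{main}. It does not depend on \S\ref{quad} -- \S\ref{ines}.

\section{Comments on the hypotheses}\label{comm}

\begin{rem}
Completeness is essential in Theorem~\ref{main}. Consider the Ricci-flat Kasner metrics $dr^2+\sum_ir^{2p_i}dx_i^2$, where $r>0$, $\sum p_i=\sum p_i^2=1$ and $p_1<0<p_2<p_3$. The eigenvalues of $W^+$ are $-p_jp_k/r^2$. They are distinct, $\det W^+<0$, and $\lambda_2/\lambda_1=p_2/p_3$ may be any constant in $(0,1)$.

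The equivalence of (b) and (c) also depends on the sign of the Einstein constant: a K\"ahler-Einstein surface with $s<0$ has $\det W^+<0$.
\end{rem}

\begin{rem}
Let $(M,h)$ satisfy (\ref{rfl}) and (\ref{cka}), and let $\lambda=(\lambda_1,\lambda_2,\lambda_3)$, so that $\lambda$ is a positive multiple of $(2,-1,-1)$. Suppose that another complete Ricci-flat metric on $M$ has an eigenvalue triple $\lambda'$ with $|\lambda'-\lambda|\le3|\lambda|/4$ everywhere. Then that metric satisfies (\ref{cka}) as well. In fact, the angle between $(2,-1,-1)$ and $(2,1,-3)$ has the sine $2/\sqrt7>3/4$, and so Theorem~\ref{main}(d) applies. In contrast with \cite{bgl}, no fall-off is required of the difference between the two metrics.
\end{rem}

\section{Appendix: the Atiyah--Hitchin metric}\label{athi}

Here we prove Proposition~\ref{sharp}. The symbols $a,b,c,\alpha,\beta,\gamma,r$ are unrelated to their earlier uses.

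The Atiyah--Hitchin metric \cite{atiyah-hitchin} is complete and hyperk\"ahler, with cubic volume growth. Off a compact surface given by $r=0$, it has the form
\[
h=dr^2+a^2\sigma_1^2+b^2\sigma_2^2+c^2\sigma_3^2,
\]
where the $\sigma_i$ are the standard left-invariant $1$-forms on $\mathrm{SU}(2)$. We use the normalization of \cite{tsai-wang}, with the sign of $b$ reversed. Thus, $a,b,c$ are smooth functions of $r\ge0$, positive for $r>0$, with $a(0)=0$ and $b(0)=c(0)=1$. They satisfy
\begin{equation}\label{ode}
2a'=1+\alpha,\qquad2b'=\beta-1,\qquad2c'=1+\gamma,
\end{equation}
where
\[
\alpha=1+\frac{b^2+c^2-a^2}{bc},\qquad\beta=\frac{a^2+c^2-b^2}{ac}-1,\qquad\gamma=1+\frac{a^2+b^2-c^2}{ab}.
\]
At $r=0$ one has $\alpha=3$ and $\beta=\gamma=0$. Moreover, $a<c$ for all $r$, since (\ref{ode}) preserves the condition $a=c$.

The nonzero half of the Weyl tensor is diagonal in the obvious frame. Its eigenvalues $\ell_a,\ell_b,\ell_c$ are twice the sectional curvatures $-a''/a$, $-b''/b$, $-c''/c$. Differentiating $\alpha,\beta,\gamma$ with the aid of (\ref{ode}), we get
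\begin{equation}\label{ell}
\ell_a=-\frac{\alpha'}a=\frac{\alpha-\beta\gamma}{bc},\quad
\ell_b=-\frac{\beta'}b=\frac{\beta-\alpha\gamma}{ac},\quad
\ell_c=-\frac{\gamma'}c=\frac{\gamma-\alpha\beta}{ab}.
\end{equation}
The definitions of $\alpha,\beta,\gamma$ then give
\begin{align}
c\alpha-a\gamma&=(c-a)\,[\,1+2(a+c)/b\,]>0,\label{cag}\\
abc\,(\ell_a-\ell_c)&=(c-a)\,[\,(1+3\beta)(a+c)/b-1+\beta\,].\label{lac}
\end{align}
At $r=0$, (\ref{ell}) yields $\ell_a=3$ and, by l'Hospital's rule, $2\ell_c=\gamma'-3\beta'=3\ell_b-\ell_c$. As the trace is zero, $\ell_b=\ell_c=-3/2$ there.

Suppose that $\ell_b<0$ on $[0,r_0)$, for some $r_0>0$. By (\ref{ell}), $\beta>0$ on $(0,r_0]$. Hence $b^2<a^2+c^2-ac<(a+c)^2$ on this interval, and (\ref{lac}) gives $\ell_a>\ell_c$ there. If we had $\ell_b(r_0)=0$, then $\ell_a=-\ell_c$ would be positive at $r_0$. Thus, by (\ref{ell}) and (\ref{cag}), at $r_0$,
\[
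ac\,\ell_b'=\beta'-\alpha'\gamma-\alpha\gamma'=(a\gamma-c\alpha)\,\ell_a<0,
\]
which is impossible at the first zero of $\ell_b$.

Therefore $\ell_b<0$ and $\ell_a>\ell_c$ for all $r\ge0$. As the trace is zero, $\ell_a>0>\ell_b$. Consequently, $\lambda_1=\ell_a>\lambda_2$ everywhere.

Finally, suppose that $\ell_b=\ell_c$ identically. Then $\Delta\tau=-\tau^4$ by Remark~\ref{contn}, so that $\tau'\ne0$ for some arbitrarily small $r>0$. The Killing field in (\ref{der}) is a multiple, by a function of $r$, of the left-invariant vector field dual to $\sigma_1$. On the orbits where $\tau'\ne0$, that left-invariant field would thus be Killing, which forces $b=c$. However, $b<c$ for all small $r>0$, by (\ref{ode}). This contradiction completes the proof.

\begin{thebibliography}{99}

\bibitem{akl} M. T. Anderson, P. B. Kronheimer and C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. \textbf{125} (1989), 637--642.

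\bibitem{atiyah-hitchin} M. Atiyah and N. Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem{biquard-gauduchon} O. Biquard and P. Gauduchon, \emph{On toric Hermitian ALF gravitational instantons}, Comm. Math. Phys. \textbf{399} (2023), 389--422.

\bibitem{bgl} O. Biquard, P. Gauduchon and C. LeBrun, \emph{Gravitational instantons, Weyl curvature, and conformally K\"ahler geometry}, arXiv:2310.14387.

\bibitem{calabi} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. \textbf{25} (1958), 45--56.

\bibitem{catino-dameno} G. Catino and D. Dameno, \emph{Conformal K\"ahler rigidity of Einstein four-manifolds}, arXiv:2607.21538.

\bibitem{cheng-yau} S. Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

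\bibitem{derdzinski} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983), 405--433.

\bibitem{local} A. Derdzinski and G. Maschler, \emph{Local classification of conformally-Einstein K\"ahler metrics in higher dimensions}, Proc. London Math. Soc. \textbf{87} (2003), 779--819.

\bibitem{moduli} A. Derdzinski and G. Maschler, \emph{A moduli curve for compact conformally-Einstein K\"ahler manifolds}, Compositio Math. \textbf{141} (2005), 1029--1080.

\bibitem{gursky-lebrun} M. J. Gursky and C. LeBrun, \emph{On Einstein manifolds of non-negative sectional curvature}, Ann. Global Anal. Geom. \textbf{17} (1999), 315--328.

\bibitem{hattori} K. Hattori, \emph{The volume growth of hyper-K\"ahler manifolds of type $A_\infty$}, J. Geom. Anal. \textbf{21} (2011), 920--949.

\bibitem{lebrun} C. LeBrun, \emph{Einstein manifolds, self-dual Weyl curvature, and conformally K\"ahler geometry}, Math. Res. Lett. \textbf{28} (2021), 127--144.

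\bibitem{li} M. Li, \emph{Classification results for conformally K\"ahler gravitational instantons}, arXiv:2310.13197.

\bibitem{ssy} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. \textbf{134} (1975), 275--288.

\bibitem{siu-yang} Y.-T. Siu and P. Yang, \emph{Compact K\"ahler-Einstein surfaces of nonpositive bisectional curvature}, Invent. Math. \textbf{64} (1981), 471--487.

\bibitem{tsai-wang} C.-J. Tsai and M.-T. Wang, \emph{Global uniqueness of the minimal sphere in the Atiyah--Hitchin manifold}, Math. Res. Lett. \textbf{29} (2022), 871--886.

\bibitem{wu} P. Wu, \emph{Einstein four-manifolds with self-dual Weyl curvature of nonnegative determinant}, Int. Math. Res. Not. IMRN 2021, no.~2, 1043--1054.

\end{thebibliography}

\end{document}
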